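\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\hd}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf The de Rham complex on the closed ball and the Baum-Connes conjecture}
\centerline{\bf for the groups $Sp(n,1)$ and $F_{4(-20)}$}
\bigskip\bigskip

\hd{0. Introduction.}

To an action of a locally compact group $G$ on a $C^*$-algebra $A$, Baum, Connes and Higson [BCH] attach an assembly map
$$K_*^G({\bf E}G,A)\rightarrow K_*(C^*_r(G,A)).$$
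The Baum-Connes conjecture with coefficients asks that this map be bijective for every $A$. This property passes to closed subgroups [CE], so a proof for a Lie group settles the conjecture for all of its discrete subgroups.

For a connected Lie group the map is injective by Kasparov's work [K2], and its image is cut out by an idempotent $\gamma$ of the ring $R(G)=KK_G(\C,\C)$. Simple groups of real rank one fall into two families.

(i) For $SO_0(n,1)$ and $SU(n,1)$ one has $\gamma=1$, by [K1] and [JK]. This also follows from the Haagerup property [HK].

(ii) For $Sp(n,1)$ ($n\geq2$) and $F_{4(-20)}$, property $T$ forces $\gamma\neq1$, and one has to leave the class of unitary representations.

We give a short proof of the following theorem, stated by P. Julg in [J1] for $Sp(n,1)$ and in [J2] for both cases of (ii).

\begin{theorem}\label{main}
The Baum-Connes conjecture with coefficients holds for every connected simple Lie group of real rank one with finite centre, in particular for $Sp(n,1)$ and $F_{4(-20)}$. Hence it holds for all discrete subgroups of these groups.
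\end{theorem}

The existing proof has three parts. Julg [J2][J3] builds a Fredholm module from the Bernstein-Gelfand-Gelfand complex of the sphere at infinity, using the Heisenberg pseudodifferential calculus. He cuts the complex in the middle degree and joins it to the $L^2$ harmonic forms of the symmetric space by a Poisson transform. Julg and Nishikawa [JN], starting from Cowling's uniformly bounded representations [C], prove the growth estimates needed to deform this module to $1$; they give the details for $Sp(n,1)$. Finally Gimperlein and Goffeng [GG] prove the commutator estimate for the Poisson transform which identifies the module with $\gamma$.

Our proof uses none of these three parts. We work with the ordinary de Rham complex of the compactified symmetric space, which is a closed ball, so that Poincar\'e's lemma gives the index. The analysis consists of Hardy's inequality in one variable, the theorems of Sobolev and Rellich, and the usual elliptic estimate for $d+d^*$. From $K$-theory we take the same general results as the earlier proof: Kasparov's theory of $\gamma$, and a theorem of Higson and Lafforgue on representations of slow growth. Both are valid in any rank.

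The plan of the homotopy is due to V. Lafforgue, who used it for Banach spaces in [L1] and for hyperbolic groups in [L3]. One completes a resolution of the trivial representation in well chosen norms, and conjugates by an exponential of the distance to the origin, as in Witten's deformation [W]. The way we recognise $\gamma$ comes from [JK]. Our Sobolev spaces are analogues, inside the ball, of the critical Sobolev spaces on the sphere used in [J2] and [JN]. What we add is the norm on jets of section 2.2, which makes all the estimates elementary.

In higher rank, strong property $T$ is an obstruction to homotopies of this kind [L2], and we have nothing to say about that case.

\bigskip
\hd{1. $K$-theory and Fredholm modules.}

\hd{1.1 Kasparov's element $\gamma$.}

Throughout, $G$ is as in theorem \ref{main}, $K$ is a maximal compact subgroup, $X=G/K$ is the symmetric space with origin $x_0$, and $l(g)=d(x_0,gx_0)$. We write $\bar X=X\cup\partial X$ for the visual compactification. Here $\partial X=G/P$, where the minimal parabolic subgroup $P$ is amenable and almost connected.

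The ring $R(G)$ acts on all the groups $K_*(C^*_r(G,A))$. We use the following properties of the idempotent $\gamma\in R(G)$; see [K2] and the survey [GJV].

a) The assembly map is injective, with image $\gamma K_*(C^*_r(G,A))$.

b) Restriction to $K$ is an isomorphism from $\gamma R(G)$ onto $R(K)$.

c) If $L$ is a closed, amenable, almost connected subgroup, then $\gamma$ restricts to $1$ in $R(L)$. By induction from $L$, it follows that $\gamma\otimes1=1$ in $KK_G(C_0(G/L),C_0(G/L))$.

\hd{1.2 Representations of slow growth.}

\begin{definition}
Let $\varepsilon>0$. An $\varepsilon$-module is a triple $(H,\pi,F)$, where $H$ is a separable ${\bf Z}/2$-graded Hilbert space, $\pi$ is an even strongly continuous representation of $G$ such that $\sup_g e^{-\varepsilon l(g)}\Vert\pi(g)\Vert<\infty$, and $F$ is an odd bounded operator such that $F^2-1$ is compact and $g\mapsto\pi(g)F\pi(g)^{-1}-F$ is a norm continuous map into the compact operators.
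\end{definition}

Homotopies are defined in the same way, with adjointable operators on Hilbert $C[0,1]$-modules. The homotopy classes form a group $R_\varepsilon(G)$, which receives a map from $R(G)$. It is the inductive limit over $C$ of the groups $KK_{G,\varepsilon l+C}(\C,\C)$ of [L2].

\begin{theorem}[Higson-Lafforgue]\label{HL}
If $\gamma=1$ in $R_\varepsilon(G)$ for every $\varepsilon>0$, then $\gamma$ acts as the identity on $K_*(C^*_r(G,A))$ for every $A$.
\end{theorem}

See [L2], th\'eor\`eme 2.3, and [GJV], section 6.2.1. In view of a), theorem \ref{main} follows from:

\begin{theorem}\label{gamma1}
For every $\varepsilon>0$ one has $\gamma=1$ in $R_\varepsilon(G)$.
\end{theorem}

\hd{1.3 Idea of the proof.}

There are two natural ways to measure the derivatives of a differential form on $X$. The Riemannian one is $G$-invariant, but gives the constant function an infinite $L^2$ norm. The Euclidean one, coming from the ball $\bar X$, gives smooth forms on $\bar X$ a finite norm, but is not invariant.

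We multiply the Euclidean norm by a high power $y^b$ of a defining function $y$ of the boundary, and take the infimum of the two norms. By Hardy's inequality, replacing $b$ by $b-1$ gives an equivalent Sobolev norm. Near the boundary, the spare factor $y$ absorbs the Euclidean distortion of any given element of $G$. This is the reason for slow growth.

In these norms the de Rham complex is a resolution of $\C$, and represents $1$. We then conjugate the action of $G$ by $y^s$ and weight the norm by $y^s$. For large $s$ the Euclidean part of the norm no longer matters, the representation is unitary, and the module represents $\gamma$.

\hd{1.4 Two lemmas on Fredholm modules.}

The first lemma is well known for unitary representations.

\begin{lemma}\label{auto}
Let $\pi$ be a strongly continuous representation of $G$ on a separable Hilbert space $H$, and $F$ a bounded operator. If $\kappa(g)=\pi(g)F\pi(g)^{-1}-F$ is compact for each $g$, then $\kappa$ is norm continuous.
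\end{lemma}

\pf The adjoint of $\pi$ is also strongly continuous, so $G$ acts continuously by conjugation on the separable Banach space ${\cal K}(H)$. For compact $T$, the function $\Vert\kappa(g)-T\Vert$ is lower semicontinuous. Hence $g\mapsto(\kappa(g),g)$ is a Borel homomorphism from $G$ to the Polish group ${\cal K}(H)\rtimes G$. Such a homomorphism is continuous ([Ke], theorem 9.10).\qed

\begin{lemma}\label{change}
Let $(H,\pi,F)$ and $(H',\pi',F')$ be $\varepsilon$-modules. Suppose that $H\subset H'$ is a continuous graded inclusion with dense range, and that $\pi',F'$ extend $\pi,F$. Then the two modules are homotopic.
\end{lemma}

\pf There is an even positive self-adjoint operator $\Lambda$ on $H'$, with bounded inverse and domain $H$, such that $\Vert v\Vert_H=\Vert\Lambda v\Vert_{H'}$. Let $p_N$ be its spectral projection for $[0,N]$.

If $T$ is bounded on both $H$ and $H'$, put $T_\theta=\Lambda^\theta T\Lambda^{-\theta}$ for $0\leq\theta\leq1$. By the three lines theorem,
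$$\Vert T_\theta\Vert_{H'}\leq\max(\Vert T\Vert_H,\Vert T\Vert_{H'}).$$
For $v\in p_NH'$, both $T_\theta v=\Lambda^{\theta-1}T_1\Lambda^{1-\theta}v$ and $T_\theta^*v=\Lambda^{-\theta}T^*\Lambda^\theta v$ are continuous in $\theta$. So $T\mapsto(T_\theta)$ is a contractive homomorphism into the adjointable operators on $C([0,1],H')$. If $T$ is compact on both spaces, then $p_NTp_N\to T$ in both norms, and therefore $(T_\theta)$ is compact.

Apply this homomorphism to $\pi(g)$ and $F$. The resulting representation is strongly continuous, since for $v\in p_NH'$ the vectors $\Lambda^{-\theta}v$ form a compact subset of $H$. We obtain a homotopy from $(H',\pi',F')$ at $\theta=0$ to a copy of $(H,\pi,F)$ at $\theta=1$.\qed

In particular, passing to an equivalent inner product does not change the class of a module.

\hd{1.5 How to recognise $\gamma$.}

The following criterion goes back to [JK], proposition 1.2. We include the argument.

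\begin{proposition}\label{recog}
Let $x\in R(G)$ come from $KK_G(C(\bar X),\C)$ through the unit $\C\to C(\bar X)$. If $x$ restricts to $1$ in $R(K)$, then $x=\gamma$.
\end{proposition}

\pf The restriction map $C(\bar X)\to C(\partial X)$ has an equivariant unital positive section. It extends $f$ to $X$ by $gx_0\mapsto\int_{\partial X}f(g\zeta)\,d\zeta$, where $d\zeta$ is the $K$-invariant probability measure. By [BS], there is therefore an exact sequence of $R(G)$-modules
$$KK_G(C(G/P),\C)\rightarrow KK_G(C(\bar X),\C)\rightarrow KK_G(C_0(G/K),\C).$$
By c), the idempotent $1-\gamma$ kills the outer terms, hence also the middle one. Thus $x\in\gamma R(G)$, and b) gives $x=\gamma$.\qed

\bigskip
\hd{2. A family of Fredholm modules on the closed ball.}

We first describe $\bar X$ near its boundary (2.1), and define our Sobolev spaces of forms (2.2 and 2.3). The group acts on them with slow growth (2.4). The resolvent of the Laplacian (2.5) and integration along rays (2.6) are bounded on them. Together these two operators give a contraction of the de Rham complex which commutes with $G$ modulo compact operators (2.7).

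The sign $\simeq$ means that each side is at most a constant times the other. Constants never depend on the point of $X$ or on the form. Without an index, $|\cdot|$ is the Riemannian norm and $\Vert\cdot\Vert$ is the norm of $L^2(X)$.

\hd{2.1 The closed ball.}

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Choose $Y_0\in\mathfrak p$ such that the positive eigenvalues of ${\rm ad}\,Y_0$ are $1$ and possibly $2$, and normalise the metric by $|Y_0|=1$. For $j=1,2$, let $\mathfrak k_j\oplus\mathfrak p_j$ be the eigenspace of $({\rm ad}\,Y_0)^2$ for $j^2$. Put
$$m=\dim X,\qquad\nu=\dim\mathfrak k_1+2\dim\mathfrak k_2,\qquad r=d(x_0,\cdot),\qquad y=1/\cosh r.$$
We identify $\bar X$ with the closed unit ball of $\mathfrak p$, sending $\exp(rv)x_0$ to $z=\tanh(r/2)v$ for $|v|=1$. This gives $\bar X$ a smooth structure, in which $y=(1-|z|^2)/(1+|z|^2)$ is a defining function of the boundary. We use polar coordinates $(v,y)\in\partial X\times[0,1)$. Note that $|d\log y|\leq1$.

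For $Z\in\mathfrak k_j$ put $Z'=j^{-1}[Y_0,Z]\in\mathfrak p_j$. Then ${\rm Ad}(\exp(-rY_0))$ maps $Z$ to $\cosh(jr)Z-\sinh(jr)Z'$, and $Z'$ to $\cosh(jr)Z'-\sinh(jr)Z$. This has two consequences.

First, the metric of $X$ is
\begin{equation}\tag{1}
\frac{dy^2}{y^2(1-y^2)}+\frac{1-y^2}{y^2}\,g_1+\frac{4(1-y^2)}{y^4}\,g_2,
\end{equation}
where $g_j$ is a metric on the $K$-invariant subbundle $T_j$ of $T\partial X=T_1\oplus T_2$ defined by $\mathfrak k_j$. Near the boundary the volume element is therefore $\simeq y^{-\nu-1}dy\,dv$.

Second, at $\exp(rY_0)x_0$ the Killing field of $Z'$ is $-\coth(jr)$ times that of $Z$, and the Killing field of $Y_0$ is $-y\sqrt{1-y^2}\,\partial_y$. The functions $\coth r$ and $\coth2r$ are smooth in $y$ on $[0,1)$. Translating by $K$, we see that every Killing field is smooth on $\bar X$ and tangent to the boundary. So {\it $G$ acts smoothly on $\bar X$}. In particular $u_g=(y\circ g^{-1})/y$ is a smooth positive function on $G\times\bar X$, and $|\log u_g|\leq l(g)$.

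Cover $\{y\leq1/2\}$ by finitely many {\it boundary charts} $U\times[0,1/2]$. On a neighbourhood of each $\bar U$, choose a frame $Z_1,\dots,Z_{m-1}$ made of orthonormal frames of $T_1$ and $T_2$, and put $Z_0=\partial_y$. The {\it weight} $w_i$ of $Z_i$ is $2$ if $Z_i$ lies in $T_2$, and $1$ otherwise. One more chart is the compact ball $B=\{y\geq1/4\}$, where we take the Cartesian frame, with all weights equal to $1$.

Let $\theta^i$ be the dual coframe, and write forms as $\omega=\sum\omega_\beta\theta^\beta$, where $\beta\subset\{0,\dots,m-1\}$. For a multi-index $\alpha$, put
$$Z^\alpha=Z_0^{\alpha_0}\cdots Z_{m-1}^{\alpha_{m-1}},\quad w(\alpha)=\sum_i\alpha_iw_i,\quad w(\beta)=\sum_{i\in\beta}w_i,\quad w(\alpha,\beta)=w(\alpha)+w(\beta).$$

By (1), in a boundary chart the fields $V_i=y^{w_i}Z_i$ are orthogonal, and their lengths are smooth and positive up to $y=0$. Their brackets are smooth combinations of the $V_i$, because $w_i+w_j\geq2$. By Koszul's formula, the Christoffel symbols in this frame are smooth up to the boundary. (Such frames are familiar from [EMM].) Consequently, for $c\in C^\infty(\bar X)$, the form $dc$ and all its covariant derivatives are $O(y)$. Likewise, all covariant derivatives of $y^t$ are $O(y^t)$, locally uniformly in $t\in{\bf R}$.

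\hd{2.2 A norm on jets.}

Put $|\omega|_k^X=(\sum_{j\leq k}|\nabla^j\omega|^2)^{1/2}$. Let $|\omega|_k^{\bar X}$ be the same expression for the Euclidean metric of the ball. At each point of $X$, these are two Hilbert norms on the space of $k$-jets of forms. For $a\geq0$ we combine them, in the manner of Peetre's $K$-functional:
$$|\zeta|_{k,a}^2=\min_{\zeta=\zeta'+\zeta''}\Big((|\zeta'|_k^X)^2+y^{2a}(|\zeta''|_k^{\bar X})^2\Big).$$
This is again a Hilbert norm on jets. In a chart, the numbers $Z^\alpha\omega_\beta$ with $|\alpha|\leq k$ are linear coordinates on the space of jets, and
\begin{equation}\tag{2}
\begin{gathered}
|\omega|_k^X\simeq\sum y^{w(\alpha,\beta)}|Z^\alpha\omega_\beta|,\qquad|\omega|_k^{\bar X}\simeq\sum|Z^\alpha\omega_\beta|,\\
|\omega|_{k,a}\simeq\sum y^{\max(a,w(\alpha,\beta))}|Z^\alpha\omega_\beta|.
\end{gathered}
\end{equation}
Indeed, the components of $\omega$ in the frame $V_i$ are the $y^{w(\beta)}\omega_\beta$. Their derivatives $V^\alpha(y^{w(\beta)}\omega_\beta)$ are related to the $y^{w(\alpha,\beta)}Z^\alpha\omega_\beta$ by a unipotent triangular matrix with constant entries. This gives the first formula, and the second is clear. The third follows by minimising one coordinate at a time.

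We shall use two rules for a differential operator $T$.

\medskip
(A) {\it If $|T\omega|\leq C|\omega|_k^X$ and $|T\omega|\leq Cy^a|\omega|_k^{\bar X}$, then $|T\omega|\leq C'|\omega|_{k,a}$. If $T$ has order $i$ and smooth coefficients on $\bar X$, and if $|T\omega|_k^X\leq Cy^j|\omega|_{k+i}^X$, then $|T\omega|_{k,a}\leq C'y^j|\omega|_{k+i,a-j}$.}

(B) {\it If $T$ has order at most $k$ and $|T\omega|\leq C|\omega|_{k+1,a}$, then $|T\omega|\leq C'|\omega|_{k,a}$.}

\medskip
For (A), apply $T$ to both terms of $\zeta=\zeta'+\zeta''$. For (B), extend a $k$-jet by setting the coordinates with $|\alpha|=k+1$ equal to zero, and use (2).

Let $\delta$ be the Riemannian adjoint of $d$. Let $\xi=y^{-2}\grad y=(1-y^2)\partial_y$; this is a smooth vector field on $\bar X$.

\begin{lemma}\label{point}
Let $c\in C^\infty(\bar X)$, $V=y^{-1}\grad c$ and $a\geq1$. Then
\begin{align*}
|c\,\omega|_{k,a}+|\iota_V\omega|_{k,a}&\leq C|\omega|_{k,a},&|d\omega|_{k,a}+|\delta\omega|_{k,a}&\leq C|\omega|_{k+1,a},\\
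|\iota_\xi\omega|_{k,a}&\leq Cy^{-1}|\omega|_{k,a},&|[d,c]\omega|_{k,a}+|[\delta,c]\omega|_{k,a}&\leq Cy\,|\omega|_{k,a-1}.
\end{align*}
\end{lemma}

\pf The corresponding estimates for $|\cdot|^X$ follow from 2.1, since $V$ and $y\xi$ are smooth combinations of the $V_i$. By (A), and since $|\cdot|_{k,a+1}\leq|\cdot|_{k,a}$, it remains to see that the operators have smooth coefficients on $\bar X$. Only $\delta=\pm*d*$ needs an argument.

By (1), $*\theta^\beta$ is $y^{2w(\beta)-\nu-1}\theta^{\beta^c}$ times a smooth function, and $w(\beta)+w(\beta^c)=\nu+1$. The operator $d$ does not lower the weight of forms, because each $d\theta^i$ is a $2$-form and $w_i\leq2$. So a term of $d$ that raises the weight by $j\geq0$ contributes to $*d*$ with a factor $y^{2j}$. The only loss is a factor $y^{-1}$, when $\partial_y$ falls on the power of $y$, and in that term $j=1$.\qed

\hd{2.3 Weighted Sobolev spaces.}

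Let $W^k$ be the usual Sobolev space of forms on $X$, with norm $\Vert\,|\omega|_k^X\Vert$. Fix once and for all
$$b=\nu+1.$$
For $k\geq b+m$ and $s\geq-1$, let $E_s^k$ be the Hilbert space of forms, locally of class $W^k$, for which
$$\Vert\omega\Vert_{k,s}=\big\Vert\,y^s|\omega|_{k,b}\big\Vert<\infty.$$
It contains the smooth forms on $\bar X$, since $b+s>\nu/2$. By Rellich's theorem on compact sets, and since $y\to0$ at infinity,
\begin{equation}\tag{3}
\hbox{the inclusion }E_{s-1}^{k+1}\subset E_s^k\hbox{ is compact for }s\geq0.
\end{equation}

Hardy's inequality along the rays of a boundary chart $\cal U$ reads
\begin{equation}\tag{4}
\Vert y^\sigma u\Vert_{L^2({\cal U})}\leq C\Vert y^{\sigma+1}\partial_yu\Vert_{L^2({\cal U})}+C\Vert u\Vert_{L^2({\cal U}\cap B)}\qquad(\sigma>\nu/2).
\end{equation}
It is obtained by integrating from $y=1/2$, and requires no condition on $u$ at $y=0$.

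\begin{lemma}\label{hardy}
If $0\leq a\leq b$ and $a+s>\nu/2$, then
$$\big\Vert\,y^s|\omega|_{k,a}\big\Vert\simeq\Vert\omega\Vert_{W^k(B)}+\sum_{\cal U}\sum_{|\alpha|=k}\sum_\beta\Vert y^{s+w(\alpha,\beta)}Z^\alpha\omega_\beta\Vert_{L^2({\cal U})}.$$
In particular $\Vert\,y^s|\omega|_{k,b-1}\Vert\simeq\Vert\omega\Vert_{k,s}$ for $s\geq0$, and $E_\nu^k=y^{-\nu}W^k$ with equivalent norms.
\end{lemma}

\pf If $|\alpha|=k$ then $w(\alpha,\beta)\geq a$, so the left side dominates the right side by (2). Conversely, take a term $y^{s+\max(a,w)}Z^\alpha\omega_\beta$, where $w=w(\alpha,\beta)$, and apply (4) $j=k-|\alpha|$ times. We reach $y^{s+\max(a,w)+j}\partial_y^jZ^\alpha\omega_\beta$. This is a derivative of order $k$ and weight $w+j$, so it is dominated by a term on the right.

The right side does not depend on $a$. The last assertions are the cases $a=b-1$ and $a=0$.\qed

\begin{lemma}\label{local}
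For $s>0$ and $R>0$ one has $\Vert\omega\Vert_{W^k(B(x,R))}\leq Cy(x)^{-s}\Vert\omega\Vert_{k,s}$ for all $x\in X$.
\end{lemma}

\pf On $B(x,R)$ we have $y\simeq y(x)$. By (2), we need only consider the terms $y^wu$ in a boundary chart, where $u=Z^\alpha\omega_\beta$ and $w=w(\alpha,\beta)<b$.

The function $f=y^b\partial_y^{b-w}u$ involves at most $b$ derivatives of $\omega$. By (2) and (A), its covariant derivatives of order at most $m$ are bounded by $C|\omega|_{k,b}$. Sobolev's inequality on Riemannian balls of a fixed small radius gives $|f|\leq Cy^{-s}\Vert\omega\Vert_{k,s}$, that is,
$$|\partial_y^{b-w}u|\leq Cy^{-s-b}\Vert\omega\Vert_{k,s}.$$
Integrate $b-w$ times from $y=1/2$, where the initial values are bounded by Sobolev's inequality. Since $s+w>0$, we get $y^w|u|\leq Cy^{-s}\Vert\omega\Vert_{k,s}$ at every point.\qed

\hd{2.4 A family of representations.}

Write $g_*=(g^{-1})^*$ for the natural action on forms. For $t\in{\bf R}$ put
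$$\pi_t(g)=y^{-t}g_*y^t=u_g^t\,g_*.$$
This action sends a jet $\zeta$ at $x$ to a jet at $gx$. Fix $k,s$ and let $|t-s|$ stay bounded. The norm $|\cdot|_k^X$ is invariant, and $|y^t\omega|_k^X\simeq y^t|\omega|_k^X$. On the other hand, $G$ acts smoothly on the compact manifold $\bar X$. So for $l(g)\leq L$,
\begin{equation}\tag{5}
\begin{aligned}
y(gx)^s\,|\pi_t(g)\zeta|_k^X&\leq C_0\,e^{|t-s|L}\,y(x)^s\,|\zeta|_k^X,\\
y(gx)^{s+b}\,|\pi_t(g)\zeta|_k^{\bar X}&\leq C_L\,y(x)^{s+b}\,|\zeta|_k^{\bar X},
\end{aligned}
\end{equation}
where {\it $C_0\geq1$ does not depend on $L$}.

Thus $\pi_t$ is a locally bounded representation on the $L^2$ sections of the jet bundle, normed by $y^s|\cdot|_{k,b}$. It is strongly continuous, as one sees on continuous sections with compact support. The same then holds on the closed invariant subspace $E_s^k$.

The next proposition is the central estimate. Its proof iterates an inequality between a strong and a weak norm, a device that goes back to Doeblin and Fortet.

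\begin{proposition}\label{growth}
Let $s\geq0$ and $\varepsilon>0$. There is a constant $C$ such that, on $E_s^k$,
$$\Vert\pi_t(g)\Vert\leq Ce^{2\varepsilon l(g)}\qquad(g\in G,\ s\leq t\leq s+\varepsilon).$$
\end{proposition}

\pf Let $l(g)\leq L$. At points where $y(x)\leq1/C_L$ we have $C_Ly^b\leq y^{b-1}$, so (5) gives
$$y(gx)^s\,|\pi_t(g)\zeta|_{k,b}\leq C_0e^{\varepsilon L}\,y(x)^s\,|\zeta|_{k,b-1}.$$
The other points lie in a ball $B_L$ about $x_0$, and there we use only the first line of (5). Integrating over $X$ and applying lemma \ref{hardy}, we get
\begin{equation}\tag{6}
\Vert\pi_t(g)\omega\Vert_{k,s}\leq C_1e^{\varepsilon L}\Vert\omega\Vert_{k,s}+C_L'\Vert\omega\Vert_{W^k(B_L)},
\end{equation}
with $C_1$ independent of $L$. Now fix $L$ so large that $C_1\leq e^{\varepsilon L}$.

For an arbitrary $g\in G$, lemma \ref{local} with exponent $s+\varepsilon$ gives
\begin{equation}\tag{7}
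\begin{aligned}
\Vert\pi_t(g)\omega\Vert_{W^k(B_L)}&\leq C\,y(g^{-1}x_0)^t\,\Vert\omega\Vert_{W^k(g^{-1}B_L)}\\
&\leq C\,y(g^{-1}x_0)^{t-s-\varepsilon}\Vert\omega\Vert_{k,s+\varepsilon}\leq Ce^{\varepsilon l(g)}\Vert\omega\Vert_{k,s}.
\end{aligned}
\end{equation}

Let $M_N$ be the supremum of $\Vert\pi_t(g)\Vert$ for $l(g)\leq NL$. Such a $g$ can be written $g_1g_2$ with $l(g_1)\leq L$ and $l(g_2)\leq(N-1)L$. Apply (6) to $g_1$ and (7) to $g_2$:
$$M_N\leq e^{2\varepsilon L}M_{N-1}+Ce^{\varepsilon NL}.$$
Hence $e^{-2\varepsilon NL}M_N$ is bounded, uniformly in $t$.\qed

\hd{2.5 The resolvent of the Laplacian.}

Put $k_0=b+2m$. From now on we only need the indices
\begin{equation}\tag{8}
k_0-m\leq k\leq k_0+5,\qquad-1\leq s\leq\nu.
\end{equation}
Let $D=d+\delta$ and $\Delta=D^2$. The following proof uses truncated weights, as in Agmon's estimates.

\begin{lemma}\label{resolvent}
For real $\lambda$ with $|\lambda|$ large enough, $D+\I\lambda:E_s^{k+1}\to E_s^k$ is an isomorphism for all $(k,s)$ in the range {\rm(8)}.
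\end{lemma}

\pf Put $\tau=2\nu+1$. The operator $D$ is self-adjoint on $L^2$ with domain $W^1$. Let $\phi>0$ be locally Lipschitz with $|d\phi|\leq\tau\phi$. Then $\phi D\phi^{-1}-D$ has norm at most $\tau$. So for large $|\lambda|$ the map $D+\I\lambda:\phi^{-1}W^1\to\phi^{-1}L^2$ is bijective, and
\begin{equation}\tag{9}
\Vert\phi\nabla v\Vert+|\lambda|\,\Vert\phi v\Vert\leq C\Vert\phi(D+\I\lambda)v\Vert,
\end{equation}
with $C$ and the threshold for $|\lambda|$ depending only on $\tau$.

By (2), $E_s^k\subset y^{-\tau}W^k$. This gives injectivity. By elliptic regularity, it also shows that each $f\in E_s^k$ equals $(D+\I\lambda)u$ for some $u\in y^{-\tau}W^{k+1}$. We must prove that $u\in E_s^{k+1}$.

Let $\chi$ run through a partition of unity on $\bar X$ subordinate to the charts, and consider the finitely many operators
$$T\omega=\chi\,y^{w(\alpha)}\sum_\beta(Z^\alpha\omega_\beta)\,\theta^\beta,\qquad|\alpha|=k.$$
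Since $w(\alpha)\geq b$, rule (A) gives $|T\omega|\leq C|\omega|_{k,b}$ and $|\nabla T\omega|\leq C|\omega|_{k+1,b}$. With lemma \ref{point}, we get $|[D,T]\omega|\leq C|\omega|_{k+1,b}$. But $T$ has scalar principal symbol, so $[D,T]$ has order at most $k$. By (B),
$$|[D,T]\omega|\leq C|\omega|_{k,b}.$$
In the other direction, we have
$$|\omega|_{k,b}\leq C\sum_T|T\omega|+C|\omega|_{k-1,b},\qquad|\omega|_{k+1,b}\leq C\sum_T|\nabla T\omega|+C|\omega|_{k,b}.$$
The first inequality is read from (2). For the second, note that the operators $\nabla_{V_i}T$ reproduce the terms of order $k+1$ in (2), up to operators of order at most $k$, to which (B) applies.

Now use (9) for $v=Tu$, with $(D+\I\lambda)Tu=Tf+[D,T]u$. For the derivatives of lower order, the equation $\I\lambda u=f-Du$ gives directly
$$|\lambda|\,|u|_{k-1,b}\leq C|f|_{k,b}+C|u|_{k,b}.$$
Take $\phi=\min(y^s,Ny^\tau)$ with $N\geq1$, so that all the norms involved are finite. Adding the estimates, we obtain
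$$\big\Vert\phi|u|_{k+1,b}\big\Vert+|\lambda|\,\big\Vert\phi|u|_{k,b}\big\Vert\leq C\Vert f\Vert_{k,s}+C\big\Vert\phi|u|_{k,b}\big\Vert,$$
where $C$ is independent of $\lambda$, $s$ and $N$. For $|\lambda|\geq C$ the last term is absorbed. Let $N\to\infty$.\qed

Fix such a $\lambda$, and put
$$S=\lambda^2(\Delta+\lambda^2)^{-1}=\lambda^2(D+\I\lambda)^{-1}(D-\I\lambda)^{-1}.$$
This operator maps $E_s^k$ to $E_s^{k+2}$, and does not depend on $(k,s)$. It preserves the degree of forms, commutes with $d$ and with $K$, and satisfies $S1=1$.

\hd{2.6 Integration along rays.}

Let $J$ be the operator of Poincar\'e's lemma on the ball. It vanishes on functions, and on forms of degree $p\geq1$ it is given in Cartesian coordinates by
$$(J\omega)(z)=\int_0^1t^{p-1}\iota_z\omega(tz)\,dt.$$
It commutes with $K$. We have $dJ+Jd=1-\Pi_0$, where $\Pi_0$ sends a function to the constant equal to its value at $x_0$, and kills forms of positive degree. Moreover $\iota_\xi J=0$, and in a boundary chart
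$$\partial_y(J\omega)_\beta=(\iota_{\partial_y}\omega)_\beta.$$

\begin{lemma}\label{cone}
One has $\Vert J\omega\Vert_{k,s}\leq C\Vert\iota_\xi\omega\Vert_{k,s+1}+C\Vert\omega\Vert_{W^k(B)}$. In particular $J$ is bounded on $E_s^k$.
\end{lemma}

\pf For $0<t\leq1$, the maps $f(z)\mapsto f(tz)$ are uniformly bounded on $W^k(B)$. Indeed, derivatives of order $j\geq m/2$ acquire a factor $t^{j-m/2}$ in $L^2$, and those of order $j<m/2$ are bounded in supremum norm because $k>m$. So $J$ is bounded on $W^k(B)$, and likewise on any larger compact ball.

By lemma \ref{hardy}, it remains to estimate $y^{s+w(\alpha,\beta)}Z^\alpha(J\omega)_\beta$ for $|\alpha|=k$. One application of (4) replaces this by $y^{s+1+w(\alpha,\beta)}Z^\alpha(\iota_{\partial_y}\omega)_\beta$, which is bounded by $Cy^{s+1}|\iota_\xi\omega|_{k,b}$. The last assertion follows from lemma \ref{point}.\qed

\hd{2.7 A family of Fredholm modules.}

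Let $H_0$ be the direct sum, over $0\leq p\leq m$, of the spaces of $p$-forms in $E_0^{k_0-p}$. For $0\leq s\leq\nu$, let $H_s$ be its closure in the corresponding sum of the spaces $E_s^{k_0-p}$. We grade $H_s$ by the parity of $p$. For $s\leq s'$, the inclusion $H_s\subset H_{s'}$ is continuous with dense range.

Define
$$Q=\lambda^{-2}\delta(S+S^2)+JS^2,\qquad\Pi=\Pi_0S^2,\qquad F=d+QdQ.$$
The operator $Q$ lowers the degree by one and gains one derivative. So $d$, $Q$, $\Pi$ and $F$ are bounded on every $H_s$, as are the $\pi_t(g)$ and multiplication by smooth functions on $\bar X$. Since $\lambda^{-2}\Delta(S+S^2)=1-S^2$,
$$dQ+Qd=1-\Pi.$$

Here $\Pi$ is an idempotent onto the constants, and $d\Pi=\Pi d=Q\Pi=0$. It follows that $dQd=d$, and that $\Pi$, $dQ$, $Qd$ are idempotents with sum $1$ and with pairwise products zero. Thus
\begin{equation}\tag{10}
H_s=\C1\oplus{\rm im}\,d\oplus{\rm im}\,Qd.
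\end{equation}
The operator $F$ is $0$ on $\C1$. It equals the isomorphism $d:{\rm im}\,Qd\to{\rm im}\,d$ on the third summand, and the inverse of this isomorphism on the second. In particular $F^2=1-\Pi$.

\begin{proposition}\label{compact}
Let $g\in G$, let $c$ be a positive smooth function on $\bar X$, and put $\rho=c\,g_*$. Then $\rho F\rho^{-1}-F$ is compact on $H_s$.
\end{proposition}

\pf Write $T'=\rho T\rho^{-1}$ for any operator $T$. Say that $T$ has {\it type} $(i,j)$ if it maps $E_s^k$ boundedly to $E_{s-j}^{k+i}$, whenever both spaces lie in the range (8). Types add under composition, provided the intermediate spaces lie in that range, as they do in our use of them below.

The operators $\rho^{\pm1}$ and $J$ have type $(0,0)$, the operators $d$ and $\delta$ have type $(-1,0)$, and $S$ has type $(2,0)$. Since $g_*$ commutes with $d$ and $\delta$, lemmas \ref{point} and \ref{hardy} show that $d'-d$ and $\delta'-\delta$ have type $(0,1)$. Hence $\Delta'-\Delta$ has type $(-1,1)$, and
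$$S'-S=-\lambda^{-2}S(\Delta'-\Delta)S'$$
has type $(3,1)$.

Next we show that $JJ'$ has type $(0,1)$. The form $\eta=J'\omega$ is killed by contraction with the gradient of $y\circ g^{-1}=u_gy$. This gradient is $y^2(u_g\xi+V)$, where $V=y^{-1}\grad u_g$. So $\iota_\xi\eta=-u_g^{-1}\iota_V\eta$, and lemmas \ref{cone} and \ref{point} give
$$\Vert J\eta\Vert_{k,s-1}\leq C\Vert\iota_\xi\eta\Vert_{k,s}+C\Vert\eta\Vert_{W^k(B)}\leq C\Vert\eta\Vert_{k,s}.$$

Put $\kappa=d'-d$. From $dJ+Jd=1-\Pi_0$, its conjugate by $\rho$, and $J\Pi_0'=0$, we obtain
$$J'-J=d\,JJ'-JJ'd+\Pi_0J'-J(\kappa J'+J'\kappa).$$
The range of $\Pi_0$ consists of constants, which lie in all our spaces. So $J'-J$ has type $(-1,1)$.

Expanding $Q'-Q$ one factor at a time, we conclude that it maps $E_s^k$ boundedly to $E_{s-1}^{k+2}$ for $k\leq k_0$ and $s\geq0$. Also $d'-d$ maps $E_s^k$ boundedly to $E_{s-1}^k$. In each case this is one derivative and one power of $y$ better than what boundedness on $H_s$ requires. By (3), both operators are compact on $H_s$, and so is $F'-F$.\qed

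\begin{theorem}\label{family}
Let $\varepsilon>0$ and $0\leq s\leq\nu$. For $s\leq t\leq s+\varepsilon$, the triples $(H_s,\pi_t,F)$ are $2\varepsilon$-modules, and they are all homotopic.
\end{theorem}

\pf The first assertion follows from propositions \ref{growth} and \ref{compact}, lemma \ref{auto}, and $F^2=1-\Pi$. For the second, write $\pi_t(g)=u_g^{t-s}\pi_s(g)$. Multiplication by $u_g^{t-s}$ depends norm continuously on $(t,g)$. Hence $\pi_t(g)F\pi_t(g)^{-1}-F$ is jointly norm continuous. The growth bound is uniform in $t$, so the family is a homotopy.\qed

\bigskip
\hd{3. Proof of the Baum-Connes conjecture for $Sp(n,1)$ and $F_{4(-20)}$.}

It remains to identify the two ends of the family. The module $(H_\nu,\pi_\nu,F)$ will represent $\gamma$, and the module $(H_0,\pi_0,F)$ will represent $1$.

\hd{3.1 The end $s=\nu$: the element $\gamma$.}

\begin{proposition}\label{endgamma}
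For every $\varepsilon>0$, the class of $(H_\nu,\pi_\nu,F)$ in $R_\varepsilon(G)$ is the image of $\gamma$.
\end{proposition}

\pf By lemma \ref{hardy}, $E_\nu^k=y^{-\nu}W^k$, and smooth forms with compact support are dense in this space. So the operator $\Phi$, equal to $(1+\Delta)^{(k_0-p)/2}y^\nu$ on $p$-forms, is an isomorphism from $H_\nu$ onto the space $L^2$ of square integrable forms on $X$. It carries $\pi_\nu$ to the natural unitary representation. Put $\tilde F=\Phi F\Phi^{-1}$.

We claim that $\Phi c\Phi^{-1}-c$ is compact for $c\in C^\infty(\bar X)$. The bundle map $[D,c]$ is $O(y)$ together with its covariant derivatives, so it is compact from $W^{i+1}$ to $W^i$ for all $i\geq0$. Hence $[(D+\I)^j,c]:W^j\to L^2$ is compact. For the same reason, $[(D\pm\I\mu)^{-1},c]$ is compact on $L^2$, with norm $O(\mu^{-2})$ for $\mu\geq1$. The formula
$$D(1+D^2)^{-1/2}=\frac1\pi\int_0^\infty\sum_\pm\big(D\pm\I\sqrt{1+\mu^2}\big)^{-1}d\mu$$
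then shows that $[f(D),c]$ is compact for every continuous function $f$ on $[-\infty,+\infty]$. Since $(1+\Delta)^{j/2}=f(D)(D+\I)^j$ for such an $f$, the claim follows.

By the claim and proposition \ref{compact} with $g=1$, the operator $\tilde F$ commutes modulo compact operators with positive smooth functions on $\bar X$, hence with $C(\bar X)$. It also commutes with $G$ modulo compact operators, norm continuously. The operators with these two properties form a $C^*$-algebra.

Let $q$ be the orthogonal projection onto the kernel of $\tilde F$, and put
$$\tilde F_\theta=\tilde F(\tilde F^*\tilde F+q)^{-\theta/2},\qquad0\leq\theta\leq1.$$
This path lies in that $C^*$-algebra. Modulo compact operators we have $\tilde F^2=1$, hence $\tilde F|\tilde F|\tilde F=|\tilde F|^{-1}$ and $\tilde F_\theta^2=1$. At $\theta=1$ we get a unitary involution modulo compact operators. So $(L^2,\tilde F_1)$ is a Kasparov module for $KK_G(C(\bar X),\C)$.

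The operator $\tilde F_1$ commutes with $K$. By (10), it maps the even forms onto the odd forms, and its kernel is spanned by the $K$-fixed vector $\Phi1$. Its class in $R(K)$ is therefore $1$. Proposition \ref{recog} shows that its class in $R(G)$ is $\gamma$.\qed

\hd{3.2 The end $s=0$, and the homotopy to 1.}

\begin{proposition}\label{endone}
For every $\varepsilon>0$, the class of $(H_0,\pi_0,F)$ in $R_\varepsilon(G)$ is $1$.
\end{proposition}

\pf The representation $\pi_0(g)=g_*$ fixes the constants and commutes with $d$. It is therefore triangular for the decomposition $H_0=\ker d\oplus{\rm im}\,Qd$. Let $\sigma$ be its diagonal part. Multiplying the off-diagonal entry by $\theta\in[0,1]$ gives representations
$$\sigma_\theta=(1-\theta)\sigma+\theta\pi_0,$$
which obey the same growth bound up to a constant.

The representation $\sigma$ preserves the three summands of (10), and $d:{\rm im}\,Qd\to{\rm im}\,d$ intertwines it. So $\sigma$ commutes with $F$, and $[\sigma_\theta(g),F]=\theta[\pi_0(g),F]$. Thus $(H_0,\sigma_\theta,F)$ is a homotopy.

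By lemma \ref{change} we may make the decomposition (10) orthogonal. At $\theta=0$ the module is then the sum of the trivial representation $\C1$, in even degree, and a module on which $F$ is equivariant with $F^2=1$. The latter is degenerate, so its class is zero.\qed

\noindent{\it Proof of theorem \ref{gamma1}.} Choose $0=s_0<s_1<\dots<s_N=\nu$ with $s_{j+1}-s_j\leq\varepsilon/2$. In $R_\varepsilon(G)$ we have
$$[H_{s_j},\pi_{s_j},F]=[H_{s_j},\pi_{s_{j+1}},F]=[H_{s_{j+1}},\pi_{s_{j+1}},F].$$
The first equality is theorem \ref{family}, and the second is lemma \ref{change}. Hence $[H_0,\pi_0,F]=[H_\nu,\pi_\nu,F]$. By propositions \ref{endone} and \ref{endgamma}, this says that $1=\gamma$ in $R_\varepsilon(G)$.\qed

\noindent{\it Proof of theorem \ref{main}.} By theorems \ref{gamma1} and \ref{HL}, $\gamma$ acts as the identity on $K_*(C^*_r(G,A))$ for every $A$. By property a) of section 1.1, the assembly map is bijective. The statement on discrete subgroups follows by restriction [CE].\qed

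\bigskip\bigskip
\centerline{\bf Bibliography.}
\bigskip

[BCH] P. Baum, A. Connes, N. Higson, {\it Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994), 240-291.

[BS] S. Baaj, G. Skandalis, {\it $C^*$-alg\`ebres de Hopf et th\'eorie de Kasparov \'equivariante}, $K$-Theory 2 (1989), 683-721.

[C] M. Cowling, {\it Unitary and uniformly bounded representations of some simple Lie groups}, in: Harmonic analysis and group representations, Liguori, Naples, 1982, 49-128.

[CE] J. Chabert, S. Echterhoff, {\it Permanence properties of the Baum-Connes conjecture}, Doc. Math. 6 (2001), 127-183.

[EMM] C. Epstein, R. Melrose, G. Mendoza, {\it Resolvent of the Laplacian on strictly pseudoconvex domains}, Acta Math. 167 (1991), 1-106.

[GG] H. Gimperlein, M. Goffeng, {\it Sharp mapping properties of Poisson transforms and the Baum-Connes conjecture}, arXiv:2512.10018.

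[GJV] M. P. Gomez Aparicio, P. Julg, A. Valette, {\it The Baum-Connes conjecture: an extended survey}, in: Advances in Noncommutative Geometry, Springer, 2019; arXiv:1905.10081.

[HK] N. Higson, G. Kasparov, {\it $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23-74.

[J1] P. Julg, {\it La conjecture de Baum-Connes \`a coefficients pour le groupe $Sp(n,1)$}, C. R. Acad. Sci. Paris, S\'er. I, 334 (2002), 533-538.

[J2] P. Julg, {\it The Bernstein-Gelfand-Gelfand complex for the groups $Sp(n,1)$ and $F_{4(-20)}$ as a Kasparov module}, arXiv:1605.07408.

[J3] P. Julg, {\it How to prove the Baum-Connes conjecture for the groups $Sp(n,1)$?}, J. Geom. Phys. 141 (2019), 105-119.

[JK] P. Julg, G. Kasparov, {\it Operator $K$-theory for the group $SU(n,1)$}, J. Reine Angew. Math. 463 (1995), 99-152.

[JN] P. Julg, S. Nishikawa, {\it Slow exponential growth representations of $Sp(n,1)$ at the edge of Cowling's strip}, arXiv:2106.10536.

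[K1] G. Kasparov, {\it Lorentz groups: $K$-theory of unitary representations and crossed products}, Soviet Math. Dokl. 29 (1984), 256-260.

[K2] G. Kasparov, {\it Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147-201.

[Ke] A. Kechris, {\it Classical descriptive set theory}, Graduate Texts in Math. 156, Springer, 1995.

[L1] V. Lafforgue, {\it $K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum-Connes}, Invent. Math. 149 (2002), 1-95.

[L2] V. Lafforgue, {\it Propri\'et\'e (T) renforc\'ee et conjecture de Baum-Connes}, in: Quanta of Maths, Clay Math. Proc., Amer. Math. Soc., 2010, 323-345.

[L3] V. Lafforgue, {\it La conjecture de Baum-Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012), 1-197.

[W] E. Witten, {\it Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982), 661-692.

\end{document}
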